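\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mz}{\mathcal{Z}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\my}{\mathcal{Y}}
\newcommand{\muu}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
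\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Inclusions with many intermediate subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B\subset A$ be an irreducible inclusion of simple unital $C^*$-algebras, or of factors, with finite index $n$. The largest known lattices of intermediate subalgebras come from elementary abelian groups and have about $n^{\frac14\log_2 n}$ elements. We prove an inverse theorem: (a) if $n$ is large and there are at least $n^{\varepsilon\log n}$ intermediate subalgebras, then some irreducible extension of $B$, contained in $A$ up to bounded index, has an elementary abelian group of rank proportional to $\log n$ in its Galois group, and (b) the lattice itself then has a chain of length proportional to $\log n$. Moreover, for every such inclusion, the number of minimal (or maximal) intermediate subalgebras is at most $n^{O(\log n/\sqrt{\log\log n})}$. The bounds in the literature are exponential in $n$, and a polynomial bound is conjectured. The proofs use string nets on surfaces of high genus, and no finite depth assumption is made.
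\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Jones introduced the index of a subfactor \cite{Jo}, and Watatani carried it over to $C^*$-algebras \cite{Wa}, an irreducible inclusion $B\subset A$ of finite index $n$ has been regarded as a quantum version of a pair of finite groups $H\subset G$. Under this analogy, the lattice $\ml(B,A)$ of intermediate subalgebras takes the place of the subgroups between $H$ and $G$. One would like to know how large this lattice can be, and whether quantum symmetry offers ways of making it large that groups do not.

The lattice is finite, by theorems of Watatani \cite{Wa2}, Teruya and Watatani \cite{TW}, and Ino and Watatani \cite{IW}. For factors, Longo \cite{Lo} bounded its cardinality by $n^{2n^2}$, and Bakshi, Das, Liu and Ren \cite{BDLR} obtained $9^n$ in type $II_1$ by means of an angle between intermediate subfactors. Bakshi and Gupta \cite{BG}, whose paper is our starting point, extended that method to simple $C^*$-algebras and to type $III$ factors; see also \cite{BGJ}. The best published bound known to us is $2^{n-1}$, due to Azzouz, Ghosh and Palcoux \cite{AGP}. For pairs of groups the maximum is of order $n^{\frac14\log_2n}$, and it is attained by elementary abelian $2$-groups; see Palcoux and Spiga \cite{PS} and the references there.

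Minimal and maximal intermediate subalgebras should be much scarcer. Guralnick and Xu \cite{GX} studied them in connection with Wall's conjecture on maximal subgroups, and it is conjectured in \cite{BDLR} that their number is polynomial in $n$. For groups this is a consequence of the classification of finite simple groups \cite{LPS,LMS}. For general inclusions the published bounds are again exponential.

In this paper we identify the source of large lattices. Suppose that $n$ is large and that
\[
|\ml(B,A)|\geq n^{\varepsilon\log n}.
\]
We show in Theorem \ref{inverse} that there is an irreducible extension $B\subset D$, contained in $A$ up to an index depending only on $\varepsilon$, such that
\[
(\Z/q\Z)^r\subset\Aut(D/B)\qquad\text{with $q$ prime and } r\geq c\,\varepsilon^2\log n .
\]
Here $c>0$ is an absolute constant. Thus a lattice of this size always comes with a classical vector space of symmetries of nearly the largest possible dimension. The passage from $A$ to $D$ cannot be avoided. Under the same hypothesis, $\ml(B,A)$ has a chain of length proportional to $\log n$ (Theorem \ref{height}). For minimal or maximal intermediate subalgebras this rate of growth is impossible: by Theorem \ref{minimal}, their number is always at most
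\[
n^{O(\log n/\sqrt{\log\log n})}.
\]
This falls short of the polynomial conjecture, which remains open.

In Section 2, we recall the bimodule calculus of an inclusion, discuss Galois groups, and define containment up to bounded index.

In Section 3, we study vectors in string-net spaces that are invariant under the mapping class group. We show that their components with a nontrivial label decay as the genus is lowered, and that labels of large dimension decay much faster. The second estimate is a topological form of the monogamy of entanglement.

In Section 4, we attach an invariant vector to each irreducible extension, and use the decay to count the extensions whose dual Q-system has few summands of small dimension. For modular categories, such vectors and their orthogonality in the limit of infinite genus appear in the work of Dymarsky and Shapere \cite{DS}; for finite groups, stabilization in high genus was studied by Dunfield and Thurston \cite{DT}. What matters here is how small a genus suffices. The bound $|\ml(B,A)|\leq n^{O(\log n)}$ is obtained on the way.

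In Section 5, we treat the remaining extensions. Many small summands force a large Galois group after a change of bounded index, in the spirit of the theorems of Isaacs and Passman \cite{IP} and of Bergman and Lenstra \cite{BL} on groups. Passing to fixed points, we can repeat the argument.

In the last section, we deduce the three theorems and record consequences for Kac algebras and fusion categories. The classification of finite simple groups is not used.

\section{Bimodules of an irreducible inclusion}

Throughout the paper, $B\subsetneq A$ is an inclusion of simple unital $C^*$-algebras with $B'\cap A=\C$ and finite Watatani index $n\geq2$. Only the standard invariant is used, so everything applies equally to irreducible subfactors of finite index. Logarithms are to base $2$, and all constants implied by $O(\cdot)$ are absolute.

\subsection{The $2$-category of an inclusion}

We recall some standard material; see \cite{LR,I,CHJP}. The bimodule ${}_BA_B$ generates a rigid $C^*$-tensor category. The connected Q-systems in this category and the bimodules between them form a rigid $C^*$-$2$-category $\mathbf C$ with simple units. We call its objects \emph{algebras}. Each of them is realized by an irreducible extension $B\subset D$ of finite index.

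We write $\alpha\colon P\to Q$ for a $P$-$Q$ bimodule, $\bar\alpha$ for its conjugate, and $\alpha\beta$ for a tensor product. The dimension $d(\alpha)$ is additive and multiplicative, and $[\alpha]=d(\alpha)^2$ is the index. A simple bimodule either is invertible and has dimension $1$, or has dimension at least $\sqrt2$. We always use standard solutions of the conjugate equations, so that the graphical calculus is spherical and a loop labelled $\alpha$ has value $d(\alpha)$.

\begin{notation}
We put $\iota={}_BA_A$, a simple bimodule with $[\iota]=n$. We write $\alpha\subset\beta$ if $\alpha$ is a direct summand of $\beta$, and $\alpha\prec\beta$ if every simple summand of $\alpha$ occurs in $\beta$. Two simple bimodules $\alpha,\alpha'$ with the same source are in the same \emph{class} if $\alpha'\cong\alpha u$ for an invertible $u$.
\end{notation}

Besides Frobenius reciprocity, we use the following facts about a simple bimodule $\alpha$.
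\begin{enumerate}
\item[(F1)] $\alpha\bar\alpha$ is a connected Q-system, and as an algebra it determines the class of $\alpha$.
\item[(F2)] The sub-Q-systems of $\alpha\bar\alpha$ are the $\lambda\bar\lambda$ given by factorizations $\alpha\cong\lambda\eta$. The map $\lambda\bar\lambda\mapsto\bar\eta\eta$ is an order-reversing bijection onto the sub-Q-systems of $\bar\alpha\alpha$. For $\alpha=\iota$, the sub-Q-systems form the lattice $\ml(B,A)$; see \cite{Bi} and \cite[Section 6]{I}.
\item[(F3)] Every unital subalgebra of $\alpha\bar\alpha$ is a sub-Q-system \cite[Theorem 4.12]{Liu}, and there are finitely many of them \cite{Wa2,AGP}.
\end{enumerate}

\begin{lemma}\label{basic}
Let $\alpha,\beta,\rho,X$ be simple.
\begin{enumerate}
\item The multiplicity of $X$ in $\bar\alpha\beta$ is at most $d(X)\min\{d(\alpha)/d(\beta),\,d(\beta)/d(\alpha)\}\leq d(X)$.
\item The product $\alpha\rho$ has at most $\min\{[\alpha],[\rho]\}$ simple summands.
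\item At most $n$ elements of $\ml(B,A)$ come from factorizations $\iota\cong\alpha\eta$ with $\alpha$ in a given class.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): This multiplicity is that of $\beta$ in $\alpha X$, and also that of $\alpha$ in $\beta\bar X$.

(2): By (1), each simple summand has dimension at least $d(\alpha)/d(\rho)$ and at least $d(\rho)/d(\alpha)$.

(3): Here $\eta$ is a simple summand of $\bar\alpha\iota$, and an isomorphism $\alpha\eta\cong\iota$ is unique up to a scalar.
\end{proof}

\subsection{Galois groups}

For simple $\beta$, let $\Gal(\beta)$ be the group of isomorphism classes of invertible $u$ with $\beta u\cong\beta$. These are the invertible summands of $\bar\beta\beta$. If $\beta={}_BD_D$, then $\Gal(\beta)$ is isomorphic to the group $\Aut(D/B)$ of automorphisms of $D$ fixing $B$ pointwise. A subgroup $H\subset\Gal(\beta)$ spans a sub-Q-system of $\bar\beta\beta$, and hence gives a factorization
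\[
\beta\cong\beta^H\gamma,\qquad \bar\gamma\gamma\cong\bigoplus_{u\in H}u,\qquad[\beta^H]=[\beta]/|H|.
\]
This is the passage to the fixed point algebra. We call a simple $\gamma$ \emph{Galois} if $\bar\gamma\gamma$ is a sum of invertible bimodules. If $\gamma$ is Galois and $H$ is normal in $\Gal(\gamma)$, then $\gamma^H$ is Galois with group $\Gal(\gamma)/H$.

For a finite group $G$, let $\rk G$ be the least $r$ such that every normal abelian subgroup of $G$ is generated by $r$ elements. Then $G$ contains $(\Z/q\Z)^{\rk G}$ for some prime $q$.

\begin{lemma}\label{galoiscount}
Let $U\colon P\to P$ and let $r\geq0$ be an integer. There are at most $d(U)^{5r+1}$ classes of Galois bimodules $\gamma$ with $\gamma\bar\gamma\prec U$ and $\rk\Gal(\gamma)\leq r$.
\end{lemma}

\begin{proof}
Put $G=\Gal(\gamma)$. The simple summands of $\gamma\bar\gamma$ are the simple objects of a full fusion subcategory $\mathcal R\simeq\Rep(G)$, so $|G|\leq d(U)^2$. Write the socle of $G$ as $V\times T$, with $V$ abelian and $T$ a product of nonabelian simple groups. The group $V$ has $r$ characters with trivial common kernel, and $T$ has a faithful irreducible representation. Choose an irreducible representation of $G$ above each of these. Their common kernel contains no minimal normal subgroup, so they generate $\Rep(G)$. Hence there are at most $d(U)^{r+1}$ possibilities for $\mathcal R$.

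Now fix $\mathcal R$ and one such equivalence $\mathcal R\simeq\Rep(G)$. For any $\gamma$ giving $\mathcal R$, the multiples of $\gamma$ form a module category over $\mathcal R$ with one simple object and a pointed dual category. It determines the algebra $\gamma\bar\gamma$. By \cite{Os,Na}, every indecomposable module category over $\Rep(G)$ with pointed dual is given by a normal abelian subgroup $L\subset G$ and a class in $H^2(L,\C^\times)$. There are at most $|G|^r$ choices of $L$. The class is determined by its alternating bicharacter, a homomorphism $L\to\widehat L$, so it has at most $|G|^r$ values.
\end{proof}

\subsection{Containment up to bounded index}

\begin{definition}\label{almost}
Let $\alpha,\beta$ be simple with source $B$, and let $\Lambda\geq1$. We write $\beta\leq_\Lambda\alpha$ if there is a bimodule $\zeta$ with
\[
\alpha\subset\beta\zeta\qquad\text{and}\qquad d(\beta)d(\zeta)\leq\Lambda\, d(\alpha).
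\]
An irreducible extension $B\subset D$ is \emph{$\Lambda$-contained} in $A$ if ${}_BD_D\leq_\Lambda\iota$.
\end{definition}

One may take $\zeta$ simple. The relation is transitive, with the constants multiplying, and it implies $[\beta]\leq\Lambda^2[\alpha]$. For $\Lambda=1$ it says that $\alpha\cong\beta\zeta$, so the extensions $1$-contained in $A$ are the intermediate subalgebras. For finite subgroups $H,L$ of a group acting outerly on $B$, the extension $B\rtimes L$ is $[L:L\cap H]$-contained in $B\rtimes H$.

The next lemma is an adaptation of Ruzsa's covering argument \cite{Ru}.

\begin{lemma}\label{covering}
If $\beta\leq_\Lambda\iota$, then $\beta\bar\beta\prec(T_1\oplus\dots\oplus T_l)\,\iota\bar\iota$ for some distinct simple summands $T_1,\dots,T_l$ of $\beta\bar\beta$, with $l\leq\Lambda$.
\end{lemma}

\begin{proof}
Fix an isometry $s\colon\iota\to\beta\zeta$ as in the definition. For a simple $T\subset\beta\bar\beta$, choose a coisometry $v\colon T\beta\to\beta$, and consider the contraction
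\[
u=(v\otimes1)(1\otimes s)\colon T\iota\to\beta\zeta.
\]
The partial trace of $v^*v$ over $T$ is a scalar, and it equals $1$ because $v^*v$ has trace $d(\beta)$. Hence $u^*u$ has trace $d(\iota)$, and the range of $u$ has dimension at least $d(\iota)$.

Choose a maximal family $T_1,\dots,T_l$ such that no two of the $T_i\iota$ have a common simple summand. The corresponding ranges are orthogonal in $\beta\zeta$, so $l\leq\Lambda$. By maximality, every $T\iota$ has a summand in common with some $T_i\iota$, and then $T\subset T_i\iota\bar\iota$.
\end{proof}

\section{String nets and invariant vectors}

\subsection{The string-net spaces}

A \emph{net} on an oriented surface is a finite embedded graph whose regions, edges and vertices are labelled by algebras, bimodules and morphisms, as in the graphical calculus of $\mathbf C$. A net $\Gamma$ on the boundary of a ball has a value $\mz(\Gamma)\in\C$.

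This value extends to nets on the boundaries of oriented handlebodies, multiplicatively under disjoint union, by the following \emph{cutting rule}. Suppose that the boundary of a properly embedded disc crosses edges of $\Gamma$ whose product is $Y$. Then
\[
\mz(\Gamma)=\sum_e\mz(\Gamma_e),
\]
where $e$ runs over an orthonormal basis of $\Hom(1,Y)$, and $\Gamma_e$ is obtained by cutting along the disc and placing $e$ and $e^*$ on its two copies. This is the handlebody invariant of \cite{CGPT}. It is well defined because the rule is Parseval's identity in a ball, and because any two systems of discs cutting a handlebody into balls are connected by isotopies, insertions and deletions of discs. Labels on the regions do not affect this argument, and all the sums are finite. The number $\mz(\Gamma)$ is invariant under orientation-preserving homeomorphisms and respects the relations of $\mathbf C$ inside any disc on the surface.

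Let $\Sigma_g$ be the oriented surface of genus $g$ with one boundary component, on which a base point $*$ is fixed. Given $T\colon P\to P$, consider the nets on $\Sigma_g$ that meet the boundary in a single edge, the \emph{tail}, which is labelled $T$ and ends at $*$. For two such nets $x,y$, draw the mirror image of $x$ on the top of $\Sigma_g\times[0,1]$ and $y$ on the bottom, and join the tails along $\{*\}\times[0,1]$. We denote the resulting value by $\la x,y\ra$; it is conjugate linear in $x$. Compare \cite{Ki}.

To compute it, present $\Sigma_g$ as a disc with $2g$ bands. Let $U_i$ be the product of the edges of $x$ running through the $i$th band, and let
\[
x^\circ\in\Hom(1,\,T\,U_1U_2\bar U_1\bar U_2\cdots)
\]
be the value of $x$ in the disc. For a tuple $\vec X=(X_1,\dots,X_{2g})$ of simple bimodules, obtain $x_{\vec X}$ from $x^\circ$ by applying $\sum_vv^*\otimes\bar v^*$ to the two ends of each band. Here $v$ runs over a maximal family of isometries $X_i\to U_i$ with orthogonal ranges. Cutting across all the bands gives
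\begin{equation}\label{innerproduct}
\la x,y\ra=\sum_{\vec X}\frac{\la x_{\vec X},y_{\vec X}\ra}{d(X_1)\cdots d(X_{2g})}.
\end{equation}
Thus the form is positive semidefinite. We let $V_g(P,T)$ be the Hilbert space it defines, and put $V_g(P)=V_g(P,1)$.

\begin{lemma}\label{size}
\begin{enumerate}
\item The nets with $U_i\prec U$ for all $i$ span a subspace of $V_g(P)$ of dimension at most $d(U)^{4g}$.
\item If each simple $X$ occurs at most $d(X)$ times in each $U_i$, then $\|x\|\leq\|x^\circ\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The vector $x_{\vec X}$ lies in a space of dimension at most $\prod_i d(X_i)^2$, and it vanishes unless all the $X_i$ occur in $U$.

(2): Apply the Cauchy--Schwarz inequality to the sums over $v$ in \eqref{innerproduct}.
\end{proof}

We need four kinds of operators on these spaces. The mapping class group of $\Sigma_g$, relative to the boundary, acts unitarily, and its fixed vectors will be called \emph{invariant}. A morphism $T\to T'$ acts on the tail, with norm at most its own. Attaching an empty handle (a one-holed torus) to the boundary, away from $*$, gives a map
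\[
j\colon V_g(P,T)\to V_{g+1}(P,T).
\]
Finally, for $Z\colon Q\to P$, adding a strand labelled $Z$ that starts next to the tail, runs once along the boundary, and ends on the other side of the tail gives a map
\[
w_Z\colon V_g(P,T)\to V_g(Q,ZT\bar Z).
\]
This last map commutes with the mapping class group.

\begin{lemma}\label{operators}
\begin{enumerate}
\item $j$ and $d(Z)^{-1/2}w_Z$ are isometries.
\item If $Z$ is simple, then $j^*w_Zj=d(Z)^{-2}w_Z$.
\item If $\psi$ is invariant, then $j^*\psi$ is invariant and does not depend on where the handle is attached.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): For $j$, cut across the two empty bands. For $w_Z$, the two new strands join into a loop that bounds an empty disc on the side of $\Sigma_g\times[0,1]$.

(2): Each of the two new bands is crossed only by $Z\bar Z$, and $\Hom(1,Z\bar Z)$ is spanned by a cup of norm $d(Z)^{1/2}$. Cutting across both bands therefore gives the factor $d(Z)^{-2}$ and leaves one strand along $\partial\Sigma_g$.

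(3): Take two of the embeddings $\Sigma_g\to\Sigma_{g+1}$ in question, composed with any mapping classes of $\Sigma_g$. After an isotopy fixed near $*$, both images meet $\partial\Sigma_{g+1}$ only in the same interval around $*$. Both complements are one-holed tori, so the embeddings differ by a mapping class of $\Sigma_{g+1}$.
\end{proof}

\subsection{Projections associated with arcs}

For the rest of this section, $K\geq2$ is a fixed integer. An \emph{arc} is a properly embedded arc in $\Sigma_g$ with ends in $\partial\Sigma_g\setminus\{*\}$. Isotopies may move the ends within that set.

The edges of a net that cross an arc $c$ have as their product a bimodule $P\to P$. Let $E_c$ insert on these edges the projection onto the sum of the trivial summands, and let $F_c$ insert the projection onto the sum of the simple summands of dimension greater than $K$. Cutting along $c\times[0,1]$ shows that $E_c$ and $F_c$ are well-defined orthogonal projections on $V_g(P,T)$. Isotypic projections commute with all morphisms, so $E_c$ and $F_c$ depend only on the isotopy class of $c$. The projections of disjoint arcs commute, and mapping classes permute the projections as they permute the arcs.

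\begin{lemma}\label{polygons}
\begin{enumerate}
\item If disjoint arcs $c_0,c,c'$ bound, together with three segments of $\partial\Sigma_g\setminus\{*\}$, a disc, then $(1-E_{c_0})E_cE_{c'}=0$.
\item Suppose that $c$ and $c'$ cross exactly once, and that $c_0$ is isotopic to the union of a half of $c$ and a half of $c'$. Then $\|F_{c_0}E_cE_{c'}\|\leq1/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): This holds because $\Hom(1,X)=0$ for a nontrivial simple $X$.

(2): A thin neighbourhood of $c\cup c'$ is a disc cut off by four arcs, one of which we may take to be $c_0$. It suffices to compute on nets that cross these arcs in single simple edges $X_0,\dots,X_3$. Inside the disc, such a net is a vector in $\Hom(1,X_0X_1X_2X_3)$. On this space $E_c$ and $E_{c'}$ are the projections onto the two noncrossing pairings of the four edges by cups, or are zero if the labels do not match. If both are nonzero, then all four labels have the same dimension, and the two normalized pairings have inner product of modulus $1/d(X_0)$. Thus $E_cE_{c'}E_c$ equals $0$ or $d(X_0)^{-2}E_c$ on each of the mutually orthogonal subspaces given by the four labels.
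\end{proof}

\subsection{Decay of invariant vectors}

\begin{proposition}\label{decay}
Let $h\geq K$, let $\psi\in V_h(P,T)$ be invariant, and put $\psi_1=(j^*)^{h-1}\psi$. Then, for every nonseparating arc $c$ in $\Sigma_1$,
\[
\|(1-E_c)\psi_1\|^2\leq2^{1-h}\|\psi\|^2\qquad\text{and}\qquad\|F_c\psi_1\|^2\leq(2/K)^{h-K}\|\psi\|^2.
\]
\end{proposition}

\begin{proof}
Put $\psi_g=(j^*)^{h-g}\psi$. All nonseparating arcs $c$ in $\Sigma_g$ are equivalent under the mapping class group, so the numbers
\[
e_g=\|(1-E_c)\psi_g\|^2,\qquad f_g=\|F_c\psi_g\|^2
\]
do not depend on $c$. It suffices to show, for $1\leq m<h$, that
\begin{equation}\label{onestep}
e_m\leq\tfrac12\,e_{m+1}\qquad\text{and}\qquad f_m\leq\min\Big\{1,\frac1m+\frac1K\Big\}f_{m+1}.
\end{equation}

\noindent\textbf{Step I:} Fix a nonseparating arc $c_0$ in $\Sigma_{m+1}$, and let $J$ be the boundary segment between its ends that does not contain $*$. Cutting along $c_0$ gives a surface $\Sigma'$ of genus $m$ with two boundary circles, one of which is $J\cup c_0$. Call an arc \emph{admissible} if it lies in $\Sigma'$, does not separate $\Sigma'$, and has both ends in $J$. By the classification of surfaces, any two admissible arcs are related, up to isotopy, by a mapping class fixing $c_0$. So, with $R=1-E_{c_0}$ or $R=F_{c_0}$, the norm $\|E_aR\psi_{m+1}\|$ is the same for all admissible $a$.

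We may regard $\Sigma_{m+1}$ as obtained from a surface $\Sigma_m$ containing $c_0$ by attaching a handle along $J$. Then $j$ commutes with $R$, and $E_aj=j$ for an admissible arc $a$ that crosses a band of this handle. Consequently, for every admissible $a$,
\begin{equation}\label{restrict}
\|R\psi_m\|\leq\|E_aR\psi_{m+1}\|.
\end{equation}
In particular, $f_m\leq f_{m+1}$.

\smallskip
\noindent\textbf{Step II:} Orient $J$. Choose disjoint admissible arcs $a_1,\dots,a_m$, one in each handle of $\Sigma'$, and points $z_1,\dots,z_m$, so that these points and the ends $a_i^\pm$ occur along $J$ in the order
\[
z_1<\dots<z_m<a_1^-<a_1^+<\dots<a_m^-<a_m^+.
\]
We may assume that the $a_i$ are radial in a collar of the circle $J\cup c_0$. Obtain $c_i$ from $a_i$ by dragging the end $a_i^+$ forward around this circle, past $c_0$, until it reaches $z_i$. The radial segment at $a_i^+$ is thereby replaced by a spiral in the collar. Each $c_i$ is admissible.

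The $m$ spirals can be taken disjoint, since their ends are in the same cyclic order. The $i$th spiral crosses the radial segment at $a_l^-$ once if $l>i$, and not at all otherwise. Thus $c_i$ and $c_l$ cross exactly once when $i<l$. The half of $c_l$ ending at $a_l^-$ and the half of $c_i$ ending at $z_i$ both lie in the collar, and their union is isotopic to $c_0$.

\smallskip
\noindent\textbf{Step III:} After $c_1$ is pushed off $a_1$, the arcs $c_0,a_1,c_1$ are as in Lemma \ref{polygons}(1). Hence $E_{a_1}$ and $E_{c_1}$ are orthogonal on the range of $1-E_{c_0}$, and \eqref{restrict} gives $2e_m\leq e_{m+1}$.

By Lemma \ref{polygons}(2), the product of any two of the projections $F_{c_0}E_{c_i}$ has norm at most $1/K$. Their sum therefore has norm at most $1+m/K$. Now \eqref{restrict} gives $mf_m\leq(1+m/K)f_{m+1}$, which completes the proof of \eqref{onestep}.
\end{proof}

\section{Counting bimodules with few small summands}

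Throughout this section, $K\geq4$ is an integer and $R$ is a fixed algebra.

\begin{notation}
For a simple $\beta$, let $\sigma_K(\beta)$ be the dimension of the sum of all simple summands of $\bar\beta\beta$ of dimension at most $K$, taken with their multiplicities. Thus $1\leq\sigma_K(\beta)\leq[\beta]$.
\end{notation}

\subsection{The invariant vector of a bimodule}

For a simple $\beta\colon R\to P$, let $\Psi^g_\beta\in V_g(R)$ be the net consisting of one loop, labelled $\beta$ and parallel to the boundary. It is invariant. Lemma \ref{operators}(2) gives
\begin{equation}\label{gram}
j^*\Psi_\beta^{g+1}=[\beta]^{-1}\Psi_\beta^g,\qquad
\la\Psi^g_\beta,\Psi^g_{\beta'}\ra=\sum_{Z\text{ simple}}\dim\Hom(Z,\bar\beta\beta')\,d(Z)^{1-2g}.
\end{equation}
For the second formula, fuse the two parallel loops and decompose $\bar\beta\beta'$. In particular, $\|\Psi_\beta^g\|$ is at least $1$ and is nonincreasing in $g$. If $\beta$ and $\beta'$ are in different classes, then $\bar\beta\beta'$ has no invertible summand, so the inner product tends to $0$ as $g\to\infty$.

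Our aim is an approximate converse to the first formula. For the rest of this subsection, fix $\beta$ with $[\beta]\leq p$ and $\sigma_K(\beta)\leq\sigma$, and put
\[
\delta=d(\beta),\qquad\Theta=\bar\beta\beta,\qquad w=w_{\bar\beta}\colon V_g(R)\to V_g(P,\Theta).
\]
Let $\kappa\colon1\to\beta\bar\beta$ be the cup, and let $\mu=1\otimes\kappa^*\otimes1\colon\Theta\Theta\to\Theta$. Sliding a strand across the side of $\Sigma_g\times[0,1]$ from the top to the bottom shows that
\begin{equation}\label{adjoint}
w^*=(\kappa^*\otimes\kappa^*)\,w_\beta,\qquad\text{and hence}\qquad ww^*=\mu(\mu\otimes1)\,w_\Theta.
\end{equation}

\begin{lemma}\label{normbound}
For $l\geq1$, we have $\|(j^*)^lw\|^2\leq(\sigma+pK^{1-2l})/\delta$.
\end{lemma}

\begin{proof}
Write $1_\Theta=\sum_vvv^*$, where the $v\colon Z_v\to\Theta$ are isometries and the $Z_v$ are simple. By \eqref{adjoint} and Lemma \ref{operators}(2),
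\[
(j^*)^lww^*j^l=\sum_vd(Z_v)^{-2l}\,\mu(\mu\otimes1)(v\otimes1\otimes\bar v)\,w_{Z_v}.
\]
The morphism $\mu(vv^*\otimes1)\mu^*$ is a partial trace of $vv^*$ tensored with $1_\beta$, so it is the scalar $d(Z_v)/\delta$. Thus $\mu(v\otimes1)$, and likewise $\mu(1\otimes\bar v)$, has norm $(d(Z_v)/\delta)^{1/2}$. The displayed operator therefore has norm at most $\delta^{-1}\sum_vd(Z_v)^{3/2-2l}$. In this sum, the terms with $d(Z_v)\leq K$ contribute at most $\sigma$, and the others at most $pK^{1-2l}$.
\end{proof}

Let $a,b$ be the arcs crossing the two bands of $\Sigma_1$, and put $E=E_aE_b$ and $Q=(1-F_a)(1-F_b)$, so that $E\leq Q$. Let $x\in V_1(P,\Theta)$ be the image of the empty net under $w$. Let $x_0\in V_1(P,\Theta)$ be the net in which the two strands of the tail are joined by a short arc.

\begin{lemma}\label{onehandle}
We have $\|x\|^2=\delta$, $Ex=[\beta]^{-1}x_0$ and $\|Qx\|^2\leq\delta\sigma^4[\beta]^{-2}$.
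\end{lemma}

\begin{proof}
The first equality is Lemma \ref{operators}(1). Each band is crossed by $\bar\beta\beta$, and the projection onto the trivial summand is $\delta^{-1}$ times a cap followed by a cup. This gives the second equality.

Let $e\in\End(\Theta)$ be the projection onto the summands of dimension at most $K$. In the central disc, $Qx$ consists of five strands that cyclically join five legs labelled $\Theta$, with $e$ placed on every leg except the tail. Each partial trace of $e$ is the scalar $\sigma_K(\beta)/\delta$. Removing the four copies of $e$ one after another, starting next to the tail, we get $\|(Qx)^\circ\|^2=\delta\,(\sigma_K(\beta)/\delta)^4$. Now apply Lemmas \ref{size}(2) and \ref{basic}(1).
\end{proof}

\begin{proposition}\label{converse}
Suppose that $g\geq2K$ and $K^g\geq p$. Then, for every invariant unit vector $\Psi\in V_{g+1}(R)$,
\[
\big|\big\la\Psi,\ [\beta]\,j\Psi_\beta^g-\Psi_\beta^{g+1}\big\ra\big|\leq\varepsilon_g:=3\sigma^{5/2}2^{-g/4}+2p^{3/2}K^{-(g-2K)/8}.
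\]
\end{proposition}

\begin{proof}
Put $\psi_i=(j^*)^{g+1-i}w\Psi\in V_i(P,\Theta)$. These vectors are invariant. By \eqref{adjoint}, we have $w^*j^gx_0=\Psi_\beta^{g+1}$. Similarly, $w^*j^gx$ is a single loop labelled $\beta$ that bounds a region of genus $g$ labelled $P$, so it is the image of $j\Psi_\beta^g$ under a mapping class. By Lemma \ref{onehandle}, the inner product to be estimated is therefore
\begin{equation}\label{split}
\la\psi_1,[\beta]x-x_0\ra=[\beta]\,\la(1-E)\psi_1,Qx\ra+[\beta]\,\la(1-Q)\psi_1,x\ra.
\end{equation}

Take $h=\lceil g/2\rceil\geq K$. With $l=g+1-h$ we have $2l-1\geq g$, so Lemma \ref{normbound} gives $\|\psi_h\|^2\leq2\sigma/\delta$. Applying Proposition \ref{decay} to $\psi_h$ and to the two arcs $a,b$, we obtain
\[
\|(1-E)\psi_1\|^2\leq\frac{8\sigma}{\delta}\,2^{-h},\qquad\|(1-Q)\psi_1\|^2\leq\frac{4\sigma}{\delta}\,(2/K)^{h-K}.
\]
By Lemma \ref{onehandle}, the two terms of \eqref{split} are at most $\sqrt8\,\sigma^{5/2}2^{-h/2}$ and $2p\,\sigma^{1/2}(2/K)^{(h-K)/2}$ in modulus. We may assume that $\sigma\leq p$, and we have $2/K\leq K^{-1/2}$. The result follows.
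\end{proof}

\subsection{A bound for the number of classes}

\begin{theorem}\label{count}
Let $U\colon R\to R$ and $p,\sigma\geq1$. The number of classes of simple $\beta$ with $\beta\bar\beta\prec U$, $[\beta]\leq p$ and $\sigma_K(\beta)\leq\sigma$ is at most
\[
d(U)^{O(K+\log\sigma+\log p/\log K)}.
\]
\end{theorem}

\begin{proof}
We may assume that $d(U)\geq2$, since otherwise there is at most one class. Let $\mathcal F$ be a finite set of such bimodules, in distinct classes, and let $W_g$ be the span of the vectors $\Psi_\beta^g$ with $\beta\in\mathcal F$. There is an integer
\[
g_0=O(K+\log\sigma+\log p/\log K)
\]
such that Proposition \ref{converse} applies for all $g\geq g_0$, and $\sum_{g\geq g_0}\varepsilon_g\leq1/2$.

For $g\geq g_0$, let $L\colon W_{g+1}\to W_g$ be the restriction of $j^*$, and let $L=u_g|L|$ be its polar decomposition. Fix $\beta\in\mathcal F$ and put $t=[\beta]^{-1}$. All vectors of $W_{g+1}$ are invariant, so \eqref{gram} and Proposition \ref{converse} give
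\[
\|(L^*L-t^2)\Psi_\beta^{g+1}\|\leq t^2\varepsilon_g.
\]
Since $\|(|L|+t)^{-1}\|\leq1/t$, it follows that $\|(|L|-t)\Psi_\beta^{g+1}\|\leq t\varepsilon_g$. Applying $u_g$ and dividing by $t$, we get
\[
\|\Psi_\beta^g-u_g\Psi_\beta^{g+1}\|\leq\varepsilon_g.
\]

For $h>g_0$, the contraction $u=u_{g_0}\cdots u_{h-1}\colon W_h\to W_{g_0}$ thus satisfies $\|\Psi_\beta^{g_0}-u\Psi_\beta^h\|\leq1/2$ for all $\beta\in\mathcal F$. As $1\leq\|\Psi_\beta^h\|\leq\|\Psi_\beta^{g_0}\|$, the unit vectors $\xi_\beta=\Psi_\beta^h/\|\Psi_\beta^h\|$ satisfy $\|u\xi_\beta\|\geq1/2$. If $M_h$ is their Gram matrix, then
\[
\tfrac14|\mathcal F|\leq\sum_{\beta\in\mathcal F}\|u\xi_\beta\|^2\leq\|M_h\|\dim W_{g_0}.
\]
By \eqref{gram}, $M_h$ tends to the identity as $h\to\infty$. Hence $|\mathcal F|\leq4\dim W_{g_0}\leq4\,d(U)^{4g_0}$, by Lemma \ref{size}(1).
\end{proof}

Taking $K=4$ and $\sigma=p$, and then using Lemma \ref{basic}(3), we obtain an estimate with no hypothesis on small summands.

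\begin{corollary}\label{crude}
For $p\geq2$, there are at most $d(U)^{O(\log p)}$ classes of simple $\beta$ with $\beta\bar\beta\prec U$ and $[\beta]\leq p$. In particular, $|\ml(B,A)|\leq n^{O(\log n)}$.
\end{corollary}

\section{Descent along Galois groups}

Throughout this section, $k\geq2$ is an integer, $p\geq2$, and
\[
K=2^k,\qquad\Lambda=K^{2k}=4^{k^2}.
\]

\subsection{From small summands to symmetries}

\begin{proposition}\label{symmetry}
Let $\beta$ be simple with $[\beta]\leq p$. Then there are a simple $\rho$, with $d(\rho)\leq K$ and $\rho\bar\rho\subset(\bar\beta\beta)^2$, and a simple $\beta'\subset\beta\rho$, such that
\[
\log|\Gal(\beta')|\geq\log\sigma_K(\beta)-O\big(K^3+k^{-1}\log p\big).
\]
\end{proposition}

\begin{proof}
Let $S$ be the set of isomorphism classes of simple summands of $\bar\beta\beta$ of dimension at most $K$. By Lemma \ref{basic}(1), $|S|\geq\sigma_K(\beta)/K^2$. Put
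\[
t=\big\lceil\sqrt{\log p}\,\big\rceil,\qquad\tau=K^{-5t-2},\qquad\tau_0=\tau/(2K^2).
\]

\noindent\textbf{Step I:} We remove the factors that many elements of $S$ have in common. Consider triples $(\rho,\my,\rho')$, where $\my$ is a nonempty set of pairwise nonisomorphic bimodules such that $\rho Y\bar\rho'\in S$ for all $Y\in\my$. All these bimodules are then simple, $d(\rho)d(Y)d(\rho')\leq K$, and $\rho\bar\rho\subset(\bar\beta\beta)^2$. Start with $(1,S,1)$.

Suppose that a nontrivial simple $X$ occurs in $Y\bar Y$ for more than $\tau_0|\my|$ elements $Y$. For each of them, a copy of $X$ generates a unital subalgebra of $Y\bar Y$. Products of length at most $K^2$ suffice to span it, because $d(Y\bar Y)\leq K^2$. By (F2) and (F3), we get a factorization $Y\cong\lambda Y'$ with $\lambda$ not invertible and $\lambda\bar\lambda\prec(1\oplus X)^{K^2}$. By Corollary \ref{crude}, there are at most $2^{O(k^2K^2)}$ possible classes of $\lambda$. Choose the most frequent one, replace $\rho$ by $\rho\lambda$, and replace $\my$ by the set of the corresponding $Y'$. Proceed symmetrically, changing $\rho'$, if a nontrivial simple $X$ occurs in $\bar YY$ for more than $\tau_0|\my|$ elements $Y$.

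Each move multiplies $d(\rho)d(\rho')$ by at least $\sqrt2$, so the process stops after at most $2k$ moves. At that point,
\[
\log|\my|\geq\log|S|-O(k^2t+k^3K^2)\geq\log|S|-O(K^3+k^{-1}\log p),
\]
where we used $k^2\sqrt{\log p}\leq k^5+k^{-1}\log p$.

Every $Y\in\my$ is a summand of $\bar\rho\bar\beta\beta\rho'$, and hence of $\bar\beta_1\beta_2$ for some simple $\beta_1\subset\beta\rho$ and $\beta_2\subset\beta\rho'$. By Lemma \ref{basic}(2), there are at most $K^2$ such pairs. We can therefore fix $\beta_1,\beta_2$ and a subset $\my'\subset\my$ with $|\my'|\geq|\my|/(2K^2)$, consisting of summands of $\bar\beta_1\beta_2$ that are either all invertible or all noninvertible. For $Y$ uniformly distributed in $\my'$, and every nontrivial simple $X$, we have
\begin{equation}\label{spread}
\Pr(X\subset Y\bar Y)\leq\tau,\qquad\Pr(X\subset\bar YY)\leq\tau.
\end{equation}

\noindent\textbf{Step II:} We show that the elements of $\my'$ are invertible. Suppose that they are not. Choose $Y_1,Y_2,\dots$ independently and uniformly in $\my'$, and let $\omega_i=Y_1\bar Y_2Y_3\cdots$ be the alternating product of length $i$.

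A product $\omega Y$ of simple bimodules is simple unless $\bar\omega\omega$ and $Y\bar Y$ have a common nontrivial simple summand. Since $\bar\omega_i\omega_i$ has at most $K^{2i}$ simple summands, \eqref{spread} gives
\[
\Pr(\omega_t\text{ is simple})\geq1-\tau\sum_{i=1}^{t-1}K^{2i}>\tfrac12.
\]

Let $\pi_i$ be the largest probability with which an alternating product of length $i$, starting with either $Y_1$ or $\bar Y_1$, is isomorphic to a prescribed simple $\omega$. Put $\pi_0=1$. If $Y\omega'\cong\omega$, then $Y\bar Y\subset\omega\bar\omega$. As $Y\bar Y$ has a nontrivial summand, this restricts the first letter $Y$ to an event of probability at most $K^{2i}\tau$. Given $Y$, the remaining product $\omega'$ must be one of the at most $K^2$ simple summands of $\bar Y\omega$. Thus $\pi_i\leq K^{2i+2}\tau\,\pi_{i-1}$, and so $\pi_t\leq K^{-3t^2}$.

On the other hand, $\beta_2\subset\beta_1Y$ and $\beta_1\subset\beta_2\bar Y$ for all $Y\in\my'$. Hence $\beta_1\omega_t$ contains $\beta_s$, where $s\in\{1,2\}$ is determined by the parity of $t$. When $\omega_t$ is simple, it is therefore one of the at most $[\beta_1]\leq K^2p$ simple summands of $\bar\beta_1\beta_s$. Since $p\leq2^{t^2}$ and $K\geq4$, we get
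\[
\Pr(\omega_t\text{ is simple})\leq K^2pK^{-3t^2}\leq\tfrac12,
\]
a contradiction.

\smallskip
\noindent\textbf{Step III:} We now have $\beta_1Y\cong\beta_2$ for all $Y\in\my'$. For a fixed $Y_0\in\my'$, the bimodules $Y\bar Y_0$ are then distinct elements of $\Gal(\beta_1)$. Take $\beta'=\beta_1$.
\end{proof}

\subsection{The descent}

Let $\muu$ be the set of bimodules $U=(T_1\oplus\dots\oplus T_l)\iota\bar\iota$ with $d(U)\leq K^2n^2$, where $1\leq l\leq\Lambda$ and the $T_i$ are distinct simple summands of $(\iota\bar\iota)^{3^k}$. Then
\[
|\muu|\leq n^{3^k\Lambda}\leq n^{\Lambda^2}.
\]
We say that a simple $\beta$ with source $B$ is \emph{covered} if $\beta\bar\beta\prec U$ for some $U\in\muu$.

\begin{proposition}\label{descent}
Let $\iota\cong\alpha\eta$ with $[\alpha]\leq p\leq n$. Then there are $m<k$, simple bimodules $\beta_0=\alpha,\beta_1,\dots,\beta_m$ of index at most $p$, Galois bimodules $\gamma_1,\dots,\gamma_m$, and simple bimodules $\rho_1,\dots,\rho_m$ of dimension at most $K$, such that:
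\begin{enumerate}
\item $\beta_i':=\beta_i\gamma_i$ is a simple summand of $\beta_{i-1}\rho_i$, and $\Gal(\gamma_i)=\Gal(\beta_i')$ has order greater than $\Lambda$;
\item all the $\beta_i$ and $\beta_i'$ are covered and are $\leq_\Lambda\alpha$;
\item $\log\sigma_K(\beta_m)=O(K^3+k^{-1}\log p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\beta_{i-1}$, apply Proposition \ref{symmetry} to obtain $\rho_i$ and $\beta_i'$, and put $G=\Gal(\beta_i')$. If $|G|\leq\Lambda p^{1/k}$, stop and put $m=i-1$. Then (3) holds, because $\log\Lambda=O(K^3)$. Otherwise put $\beta_i=(\beta_i')^G$, so that $\beta_i'\cong\beta_i\gamma_i$ with $\gamma_i$ Galois. In this case,
\[
[\beta_i]\leq K^2[\beta_{i-1}]/|G|<p^{-1/k}[\beta_{i-1}].
\]
The process therefore stops with $m<k$, and (1) holds.

From $\beta_{i-1}\subset\beta_i'\bar\rho_i$ and $d(\beta_i')\leq Kd(\beta_{i-1})$, we get $\beta_i\leq_1\beta_i'\leq_{K^2}\beta_{i-1}$. Hence all the $\beta_i$ and $\beta_i'$ are $\leq_\Lambda\alpha\leq_1\iota$. Moreover,
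\[
\beta_i\bar\beta_i\subset\beta_i'\bar\beta_i'\subset\beta_{i-1}\rho_i\bar\rho_i\bar\beta_{i-1}\subset(\beta_{i-1}\bar\beta_{i-1})^3.
\]
So $\beta_i\bar\beta_i$ and $\beta_i'\bar\beta_i'$ are summands of $(\iota\bar\iota)^{3^k}$, of dimension at most $K^2n$. Lemma \ref{covering} now gives (2).
\end{proof}

\begin{lemma}\label{lists}
Suppose that $n\geq K^2$ and $p\leq n$.
\begin{enumerate}
\item As $\alpha$ varies, at most $n^{O(\log p/k)+\Lambda^{O(1)}}$ classes occur as $\beta_m$ in Proposition \ref{descent}.
\item Let $\beta$ be simple with $[\beta]\leq n$. There are at most $n^{20r+\Lambda^{O(1)}}$ classes of Galois $\gamma$ such that $\rk\Gal(\gamma)\leq r$ and $\beta\gamma$ is simple and covered.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $U\in\muu$ has $d(U)\leq n^3$. For (1), apply Theorem \ref{count} to each $U$. For (2), note that $\gamma\subset\bar\beta\beta\gamma$. Thus $\gamma\bar\gamma\prec\bar\beta U\beta$ for some $U\in\muu$, and $d(\bar\beta U\beta)\leq n^4$. Now apply Lemma \ref{galoiscount}.
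\end{proof}

\section{The lattice of intermediate subalgebras}

We keep the notation $K=2^k$ and $\Lambda=4^{k^2}$, where $k\geq2$. If $n<K^2$, then $|\ml(B,A)|\leq n^{O(k)}$ by Corollary \ref{crude}, and the estimates \eqref{rankbound} and \eqref{minbound} below are immediate. In proving them we may therefore assume that $n\geq K^2$.

\subsection{Large lattices come from elementary abelian groups}

\begin{proposition}\label{byrank}
Let $r$ be the maximum of $\rk\Gal(\beta)$ over all simple $\beta\leq_\Lambda\iota$. Then
\begin{equation}\label{rankbound}
|\ml(B,A)|\leq n^{O(\log n/k+kr)+\Lambda^{O(1)}}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition \ref{descent}, with $p=n$, to each intermediate subalgebra. We count the classes of $\alpha$ by retracing the descent. There are $k$ choices of $m$, and Lemma \ref{lists}(1) bounds the number of classes of $\beta_m$.

Suppose that $\beta_i$ has been chosen. By Lemma \ref{lists}(2), there are at most $n^{20r+\Lambda^{O(1)}}$ classes of $\gamma_i$, and hence of $\beta_i'$. Next, $\bar\rho_i\subset\bar\beta_i'\beta_{i-1}$ and $\beta_{i-1}$ is covered. So $\bar\rho_i\rho_i\prec\bar\beta_i'U\beta_i'$ for some $U\in\muu$, and the latter bimodule has dimension at most $n^5$. By Corollary \ref{crude}, there are at most $|\muu|\,n^{O(k)}$ classes of $\bar\rho_i$. Finally, $\beta_{i-1}$ is one of the at most $K^2$ simple summands of $\beta_i'\bar\rho_i$.

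After fewer than $k$ such steps we reach the class of $\alpha$, and Lemma \ref{basic}(3) completes the count.
\end{proof}

\begin{theorem}\label{inverse}
There are absolute constants $c,C>0$ with the following property. Let $0<\varepsilon<1$, and put $\Lambda_\varepsilon=2^{C/\varepsilon^2}$. Let $B\subset A$ be an irreducible inclusion of simple unital $C^*$-algebras, or of factors, of finite index $n$, and suppose that
\[
\log n\geq\Lambda_\varepsilon\qquad\text{and}\qquad|\ml(B,A)|\geq n^{\varepsilon\log n}.
\]
Then there is an irreducible extension $B\subset D$, $\Lambda_\varepsilon$-contained in $A$, such that $\Aut(D/B)$ contains $(\Z/q\Z)^r$ for some prime $q$ and some $r\geq c\,\varepsilon^2\log n$.
\end{theorem}

\begin{proof}
Choose $k=O(1/\varepsilon)$ so that the term $O(\log n/k)$ in \eqref{rankbound} is at most $\frac\varepsilon3\log n$. If $C$ is large enough, then $\Lambda\leq\Lambda_\varepsilon$, and the term $\Lambda^{O(1)}$ is also at most $\frac\varepsilon3\log n$. The remaining term $O(kr)$ must then be at least $\frac\varepsilon3\log n$. Let $D$ be the extension given by a bimodule $\beta$ at which the maximum $r$ is attained.
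\end{proof}

\begin{remark}
\begin{enumerate}
\item There is a converse for $D$. The inclusion $B\subset D$ has index at most $\Lambda_\varepsilon^2n$, and the subgroups of $(\Z/q\Z)^r$ give it at least $2^{\lfloor r^2/4\rfloor}$ intermediate subalgebras. So it satisfies a lower bound of the same form, with a constant multiple of $\varepsilon^4$ in place of $\varepsilon$.
\item One cannot require $D\subset A$. Let $G=\mathbb F_3^m\rtimes H$, where $H=\{\pm1\}$, act outerly on a $II_1$ factor $M$. The inclusion $M^G\subset M^H$ has index $3^m$ and one intermediate subfactor for each subspace of $\mathbb F_3^m$. All of these have trivial Galois group over $M^G$, since every subgroup containing $H$ is its own normalizer. The symmetries appear in $D=M$, which is $2$-contained in $M^H$.
\end{enumerate}
\end{remark}

\subsection{Minimal and maximal intermediate subalgebras}

For a minimal intermediate subalgebra, that is, an atom of $\ml(B,A)$, there is no need to retrace the descent. The next proposition shows that any sufficiently large extension which it almost contains leaves only polynomially many possibilities for it. As in \cite{AGP}, we use B\'ezout's inequality \cite{He}: the common zero set in $\C^N$ of polynomials of degree at most $n$ has at most $n^N$ irreducible components.

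\begin{proposition}\label{stabilizer}
Let $\beta$ be simple with source $B$ and $[\beta]>\Lambda$. At most $n^{3\Lambda^4}$ minimal intermediate subalgebras are given by factorizations $\iota\cong\alpha\eta$ with $\beta\leq_\Lambda\alpha$.
\end{proposition}

\begin{proof}
The bimodule $\bar\beta\iota$ is a right module over the Q-system $\bar\iota\iota$; let $\nu$ denote the action. For $e\in\End(\bar\beta\iota)$, define a subobject $S_e$ of $\bar\iota\iota$ by
\[
\Hom(X,S_e)=\{v\in\Hom(X,\bar\iota\iota):\ e\,\nu(1\otimes v)=\nu(e\otimes v)\}\qquad(X\text{ simple}).
\]
It is the commutant of $e$, so it is a unital subalgebra, and hence a sub-Q-system by (F3). The module endomorphisms of $\bar\beta\iota$ form the algebra $\End(\bar\beta)\otimes1=\C$. Thus $S_e=\bar\iota\iota$ only when $e$ is a scalar.

\smallskip
\noindent\textbf{Step I:} Let $\iota\cong\alpha\eta$ be as in the statement, and choose a simple $\zeta$ with $\alpha\subset\beta\zeta$ and $d(\beta)d(\zeta)\leq\Lambda d(\alpha)$. Then $\zeta$ is a summand of $\bar\beta\alpha$, and a proper one because $[\beta]>\Lambda$. Let $e_0$ be the projection onto a copy of it, and put $e=e_0\otimes1_\eta$. We have $\bar\eta\eta\subset S_e\neq\bar\iota\iota$. By (F2), $\bar\eta\eta$ is a maximal sub-Q-system, so $S_e=\bar\eta\eta$. In particular, $S_e$ determines the intermediate subalgebra.

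Write $\End(\bar\beta\iota)=\bigoplus_\omega M_{m_\omega}(\C)$, where $\omega$ runs over the distinct simple summands. By Lemma \ref{basic}, there are at most $n$ blocks, and
\[
\sum_{\omega\subset\zeta\eta}m_\omega\leq\frac{d(\beta)}{d(\iota)}\sum_{\omega\subset\zeta\eta}d(\omega)\leq\frac{d(\beta)d(\zeta)d(\eta)}{d(\iota)}\leq\Lambda.
\]
So $e$ lies in a sum $\me$ of at most $\Lambda$ blocks, of dimension $N\leq\Lambda^2$. There are at most $n^\Lambda$ choices of $\me$.

\smallskip
\noindent\textbf{Step II:} We fix $\me$ and show that the finite set $\mathcal S=\{S_e:e\in\me\}$ has at most $n^{2N^2}$ elements. For $S\in\mathcal S$, consider the linear subspace $\me_S=\{e\in\me:S\subset S_e\}$. We have $\me_{S'}\subset\me_S$ if and only if $S\subset S'$. The space $\me$ is the union of these finitely many subspaces, so it is one of them.

The subobject $S_e$ is the kernel of a linear map that depends linearly on $e$ and is defined on $\bigoplus_X\Hom(X,\bar\iota\iota)$, a space of dimension at most $n$. The set $\{e\in\me_S:S_e\neq S\}$ is where the rank of this map drops, so it is cut out in $\me_S$ by minors of degree at most $n$. It is also the union of the $\me_{S'}$ properly contained in $\me_S$. The maximal ones among these are its irreducible components, and so there are at most $n^N$ of them. Every $\me_S$ is reached from $\me$ in at most $N$ such steps. Hence $|\mathcal S|\leq(1+n^N)^N\leq n^{2N^2}$.

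Altogether, there are at most $n^{\Lambda+2\Lambda^4}$ possibilities.
\end{proof}

\begin{theorem}\label{minimal}
Let $B\subset A$ be an irreducible inclusion of simple unital $C^*$-algebras, or of factors, of finite index $n$. For all $p\geq2$ and all integers $k\geq2$, the number of minimal intermediate subalgebras of index at most $p$ over $B$ is at most
\begin{equation}\label{minbound}
n^{O(\log p/k)+2^{O(k^2)}}.
\end{equation}
In particular, for $n\geq4$, the number of minimal intermediate subalgebras and the number of maximal ones are both at most
\[
n^{O(\log n/\sqrt{\log\log n})}.
\]
\end{theorem}

\begin{proof}
We may assume that $p\leq n$. Apply Proposition \ref{descent} to each of the subalgebras to be counted. Those with $m=0$ are accounted for by Lemmas \ref{lists}(1) and \ref{basic}(3).

Suppose that $m\geq1$. The group $\Gal(\gamma_m)$ has order greater than $\Lambda$. Let $H$ be maximal among its normal subgroups of index greater than $\Lambda$, and put $G=\Gal(\gamma_m)/H$. We claim that $\rk G\leq2\Lambda$. Indeed, a nontrivial normal abelian subgroup $L$ of $G$ contains a minimal normal subgroup $V$ of $G$, and $[G:V]\leq\Lambda$ by the choice of $H$. The group $V$ is generated by one conjugacy class, which has at most $\Lambda$ elements since $V$ is abelian. As $|L/V|\leq\Lambda$, the claim follows.

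Put $\beta=\beta_m\gamma_m^H$. This is a left factor of $\beta_m'$, so it is simple and covered, and $\beta\leq_\Lambda\alpha$. Also $[\beta]\geq|G|>\Lambda$. By the two parts of Lemma \ref{lists}, at most $n^{O(\log p/k)+\Lambda^{O(1)}}$ classes of $\beta$ occur. By Proposition \ref{stabilizer}, each of them arises from at most $n^{3\Lambda^4}$ minimal intermediate subalgebras. This proves \eqref{minbound}.

For the last assertion, take $p=n$ and $k=\max\{2,\lfloor c\sqrt{\log\log n}\rfloor\}$, with a small absolute constant $c$. By (F2), the maximal intermediate subalgebras correspond to the minimal ones of the dual inclusion, which has the same index.
\end{proof}

\subsection{Lattices of small height}

\begin{theorem}\label{height}
Let $B\subset A$ be as in Theorem \ref{minimal}, and let $\ell$ be the length of a longest chain in $\ml(B,A)$. Then, for every integer $k\geq2$,
\[
|\ml(B,A)|\leq n^{O(\log n/k)+\ell\,2^{O(k^2)}}.
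\]
In particular, if $0<\varepsilon<1$ and $|\ml(B,A)|\geq n^{\varepsilon\log n}$, then $\ell\geq2^{-O(1/\varepsilon^2)}\log n$.
\end{theorem}

\begin{proof}
Every intermediate subalgebra is the end of a chain $B=P_0\subset\dots\subset P_s$, with $s\leq\ell$, in which $P_i$ is a minimal intermediate subalgebra of $P_{i-1}\subset A$. Put $a_i=\lceil\log[P_i:P_{i-1}]\rceil$. Each of these indices is at least $2$, so $\sum_ia_i\leq2\log n$, and there are at most $n^2$ possible sequences $(a_i)$. Given the sequence and $P_{i-1}$, there are at most $n^{O(a_i/k)+2^{O(k^2)}}$ choices of $P_i$, by \eqref{minbound}. Multiplying these bounds proves the first assertion. For the second, take $k$ to be a large constant multiple of $1/\varepsilon$.
\end{proof}

Since $\ell\leq\log n$ always holds, a lattice with $n^{\varepsilon\log n}$ elements has the largest possible height, up to a factor depending only on $\varepsilon$. We end with two special cases of Theorem \ref{minimal}.

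\begin{corollary}
For $n\geq4$, each of the following numbers is at most $n^{O(\log n/\sqrt{\log\log n})}$:
\begin{enumerate}
\item the number of minimal, or of maximal, left coideal $*$-subalgebras of a Kac algebra of dimension $n$;
\item the number of maximal fusion subcategories of a unitary fusion category of global dimension $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Up to duality, the two lattices are those of the crossed product by an outer action \cite{ILP} and of the Longo--Rehren inclusion \cite{I2}. Both inclusions are irreducible and have index $n$.
\end{proof}

\end{document}
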